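\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\renewcommand{\theenumi}{\alph{enumi}}

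\begin{document}

\title{$F$-pure stable varieties without demi-normal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $n\geq 3$, we construct a normal, Gorenstein, log canonical $n$-fold with ample canonical bundle, over a discretely valued field of residue characteristic $p$, that has no flat proper model with demi-normal or weakly normal special fiber, even after base change. The field may have characteristic $0$ or $p$, and in the second case the variety is $F$-pure. Hence no moduli theory of these varieties based on flat families with semi-log canonical fibers is proper, whatever polarization or boundary is added. We also describe their stable limits, which answers a question of Posva.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, a stable variety over a punctured curve has a stable limit after a finite base change \cite[Section 2.4]{KolBook}. One step of the proof concerns depth. The minimal model program produces a family $\sX$ for which the pair $(\sX,\sX_0)$ is log canonical, and one must then show that the special fiber $\sX_0$ is $S_2$. This follows from the local vanishing theorem of \cite{KolLocal}. Patakfalvi and Schwede \cite{PS} proved the corresponding theorem for sharply $F$-pure pairs, with a view toward moduli of varieties of general type in characteristic $p$. They pointed out that $F$-pure varieties can degenerate to varieties that are only log canonical, so that moduli theory needs more than the $F$-pure case.

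For families of surfaces, the special fiber is $S_2$ when $p>5$ \cite{ABP}. In higher dimension two kinds of counterexamples are known.
\begin{itemize}
\item Koll\'ar \cite{Kol3folds} found stable families of $3$-dimensional \emph{pairs} with non-$S_2$ special fiber in every characteristic. The general fibers are not Cohen--Macaulay.
\item Posva \cite{Posva} found such families of \emph{pairs} with klt Cohen--Macaulay general fibers, in dimension $\max\{p,3\}$.
\end{itemize}
These theorems concern one particular limit, the one selected by a boundary divisor. Posva asked whether similar families exist without boundary, in particular when $p\gg n$ or when the general fiber is Cohen--Macaulay or $F$-injective \cite[Section 1.1]{Posva}.

We show that a variety can fail to have any acceptable limit at all. Below, $O$ is an excellent discrete valuation ring with fraction field $K$ and algebraically closed residue field of characteristic $p$. Extensions of $O$ are rings of the same kind. In both of the following statements $K$ can be chosen to have characteristic $p$ or characteristic $0$.

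\medskip
\noindent{\bf Corollary \ref{cor:main}.} {\it For every prime $p$ and every $n\geq3$ there are such a ring $O$ and a projective, geometrically normal, Gorenstein, log canonical $n$-fold $X$ over $K$, with $\omega_X$ ample, that has the following property. Over no extension of $O$ does $X$ have a flat proper model whose special fiber is demi-normal or weakly normal. If $K$ has characteristic $p$, then $X$ is geometrically $F$-pure. The same holds with $\omega_X\cong\sO_X$ in place of ampleness.}
\medskip

The model is not assumed to be projective, $\bQ$-Gorenstein or log canonical. Semi-log canonical schemes are demi-normal, and $F$-injective schemes are weakly normal, so $X$ has no limit of either kind. Thus any moduli functor of flat proper families with such fibers fails the valuative criterion of properness as soon as it contains $X$, with any boundary or polarization. In particular, there is no integer $N$ such that the moduli of stable threefolds of every volume are proper over $\bZ[1/N]$. The singularities of $X$ are very simple: \'etale locally, they are the product of a cone over an elliptic curve with a smooth variety.

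When $\omega_X$ is ample, the limit predicted by the minimal model program does exist, and we write it down. This answers Posva's question with all of its additional conditions imposed at once.

\medskip
\noindent{\bf Corollaries \ref{cor:three} and \ref{cor:four}.} {\it For every $p$ and $n\geq3$ there is a stable family $\sX\to\Spec O$ of $n$-folds, without boundary, whose generic fiber is as above and whose special fiber is reduced but not $S_2$. If $n\geq4$, one can arrange that $K_\sX$ is Cartier, that $\sX_0$ is regular in codimension one, and that the normalization of $\sX_0$ is $F$-pure and a local complete intersection.}
\medskip

The technical result behind these statements is an extension theorem.

\medskip
\noindent{\bf Theorem \ref{thm:extend}.} {\it Let $\sX$ be a flat model over $O$ of a geometrically normal variety, and let $\sA$ be an abelian scheme over $O$. If $\sX_0$ is weakly normal or demi-normal, then every morphism $\sX_K\to\sA_K$ extends to $\sX$.}
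\medskip

Our variety $X$ maps to an elliptic curve $E'$. On the smooth locus of $X$ this map factors through a homomorphism $\sA\to E'$ whose reduction is inseparable. On the singular locus of $X$ its reduction is separable. Theorem \ref{thm:extend} shows that these two facts cannot hold together on a weakly normal or demi-normal special fiber.

\begin{remark}
Several ingredients are borrowed. The quotients we use are of the kind introduced by Igusa \cite{Igusa}. Points or line bundles of order $p$ that specialize to zero underlie the examples of Katsura--Ueno \cite{KU} and Brivio \cite{Brivio}, and Koll\'ar's examples \cite{Kol3folds} also come from cones over degenerating data on elliptic curves. The effect of wild elliptic fibers on depth is studied in \cite{ABP}. That vanishing of $R^1\mu_*\sO$ forces maps to abelian varieties to descend along $\mu$ is classical, cf.\ \cite[Lemma 8.1]{Kawamata}.

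Our varieties are not klt, and their volumes grow with $p$. We do not settle the case of smooth or klt generic fibers in large characteristic; see Question \ref{q:klt}.
\end{remark}

\section{Preliminaries on degenerations}

\begin{notation}
Fix a prime $p$. A \emph{base ring} is an excellent discrete valuation ring $O$ whose residue field $k$ is algebraically closed of characteristic $p$. We write $t$ for a uniformizer and $K$ for the fraction field. An \emph{extension} of $O$ is a local inclusion of $O$ in another base ring. A \emph{finite extension} is a localization, at a maximal ideal, of the integral closure of $O$ in a finite extension of $K$. It has residue field $k$.

Varieties are geometrically integral. A \emph{model} of a $K$-variety $X$ is a flat separated $O$-scheme $\sX$ of finite type with an isomorphism $\sX_K\cong X$. The subscript $0$ denotes the special fiber. By Serre's criterion, if $X$ is normal and $\sX_0$ is reduced, then $\sX$ is normal. For singularities of pairs we follow \cite[Section 2.1]{KolSing}.
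\end{notation}

\begin{definition}
Let $V$ be a reduced scheme of finite type over $k$. It is \emph{weakly normal} if every finite birational universal homeomorphism $V'\to V$ with $V'$ reduced is an isomorphism. It is \emph{demi-normal} if it is $S_2$ and its codimension one points are regular points or nodes \cite[1.41 and 5.1]{KolSing}.
\end{definition}

Both conditions are local. $F$-injective schemes, and so $F$-pure ones, are weakly normal \cite{Schwede}. We treat the two conditions side by side because inseparable nodes, which exist when $p=2$, are not weakly normal.

\begin{definition}
As in \cite{KolBook,Posva}, a flat projective morphism $\sX\to\Spec O$ with $\sX$ normal is a \emph{stable family} if $K_\sX$ is $\bQ$-Cartier and ample and $(\sX,\sX_0)$ is log canonical.
\end{definition}

\begin{lemma}\label{lem:roots}
Let $V$ be weakly normal or demi-normal, and let $\Sigma\subseteq V$ be closed of codimension at least two. If $a\in\Gamma(V,\sO_V)$ is a $p$-th power on $V\setminus\Sigma$, then it is a $p$-th power on $V$.
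\end{lemma}

\begin{proof}
Write $a=b^p$ on $V\setminus\Sigma$. If $V$ is $S_2$, then $b$ extends to $V$. In any case, the subalgebra $\sO_V[b]$ of the sheaf of total quotient rings defines a finite birational universal homeomorphism onto $V$. So $b$ also extends if $V$ is weakly normal.
\end{proof}

\begin{lemma}\label{lem:node}
Let $\sX$ be a normal model with reduced special fiber. Let $y$ be a codimension one point of $\sX_0$ that is a regular point or a node of $\sX_0$. If $\mu:\sY\to\sX$ is proper and birational and $\sY$ is normal, then $(R^1\mu_*\sO_\sY)_y=0$.
\end{lemma}

\begin{proof}
The scheme $S=\Spec\sO_{\sX,y}$ is a normal Gorenstein surface. The different of $(S,S_0)$ on the normalization of $S_0$ is the conductor, which is reduced. By inversion of adjunction for excellent surfaces \cite[Theorem 5.1]{Tanaka}, the pair $(S,S_0)$ is log canonical. Since $S_0$ is a Cartier divisor through the closed point, $S$ is canonical. Hence $S$ has a rational singularity \cite[Proposition 2.28]{KolSing}. By the Leray spectral sequence, $H^1(\sO)$ of a normal modification of $S$ injects into $H^1(\sO)$ of a resolution dominating it, which is zero.
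\end{proof}

\begin{lemma}\label{lem:lc}
Let $Q$ be smooth over $O$, and let $\Delta$ be a reduced simple normal crossing divisor on $Q$. Let $\beta:\sY\to Q$ be a flat family of nodal curves such that $\sY_K$ is smooth over $K$. Then $(\sY,\beta^*\Delta)$ is log canonical.
\end{lemma}

\begin{proof}
The question is \'etale local, and it is clear where $\beta$ is smooth. At a node of a fiber, $\sY$ is \'etale locally given by $uv=c$ in $Q\times\bA^2$ \cite[Tag 0CBY]{Stacks}. Here $c$ is a function on $Q$, and $c\neq 0$ since $\sY_K$ is smooth. Forgetting $v$ gives a birational morphism to $Q\times\bA^1$. The sheaf $\omega_{\sY/Q}$ is generated by $du/u$. So $K_\sY+\beta^*\Delta$ is the crepant pullback of
\[
K_{Q\times\bA^1}+\Delta\times\bA^1+(u=0),
\]
and this last pair has simple normal crossings.
\end{proof}

Our construction starts from two elliptic curves.

\begin{lemma}\label{lem:curves}
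There are base rings $O$, both of characteristic $p$ and of characteristic $0$, over which there exist
\begin{enumerate}
\item an elliptic curve $A$ with a section $\alpha$ of order $p$ such that $\alpha_0$ has order $p$, and
\item an elliptic curve $E$ with a section $\epsilon$ of order $p$ such that $\epsilon_0=0$.
\end{enumerate}
In characteristic $p$ one can take $O$ to be a local ring of a smooth curve over $k$.
\end{lemma}

\begin{proof}
In characteristic $p$, let $A$ be a constant ordinary curve. Let $E$ be a non-isotrivial family over a smooth curve, localized at a supersingular fiber. Its generic fiber is ordinary, so it has a point $\epsilon$ of order $p$ after a finite extension. Since $E_0$ is supersingular, $\epsilon_0=0$.

In characteristic $0$, let $A=E$ be a lift of an ordinary curve to the Witt vectors of $k$. After a finite extension, all $p^2$ points of $A_K[p]$ are rational. Since $A[p]$ is finite and flat, they reduce onto $A_0[p](k)\cong\bZ/p$. Take $\alpha$ outside the kernel of reduction, and $\epsilon\neq0$ inside it.
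\end{proof}

\section{Morphisms to abelian schemes}

\begin{theorem}\label{thm:extend}
Let $\sX$ be a model of a geometrically normal $K$-variety, and let $\sA$ be an abelian scheme over $O$. If $\sX_0$ is weakly normal or demi-normal, then every morphism $\sX_K\to\sA_K$ extends to a morphism $\sX\to\sA$.
\end{theorem}

\begin{proof}
Let $\Gamma\subseteq\sX\times_O\sA$ be the closure of the graph. We must show that $\Gamma\to\sX$ is an isomorphism. The formation of $\Gamma$ commutes with flat base change, so we may replace $O$ by a finite extension. This does not change $\sX_0$, and $\sX$ remains normal.

The reduced fiber theorem \cite[Tag 09IL]{Stacks} says that, after a finite extension, the normalization $\sY$ of $\Gamma$ is smooth over $O$ at the generic points of its fibers. Since $\sY_0$ is $S_1$, it is then reduced. Let $\mu:\sY\to\sX$ and $g:\sY\to\sA$ be the projections. The morphism $\mu$ is proper and birational, and $\mu_*\sO_\sY=\sO_\sX$. It is an isomorphism over $\sX_K$ and over the generic points of $\sX_0$. It is enough to show that $\mu$ is finite.

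\smallskip
{\bf Step 1: $R^1\mu_*\sO_\sY=0$.}
Multiplication by $t$ on $\sO_\sY$ gives an exact sequence
\begin{equation}\label{eq:seq}
0\to\sO_{\sX_0}\to\mu_*\sO_{\sY_0}\to R^1\mu_*\sO_\sY\xrightarrow{\ t\ }R^1\mu_*\sO_\sY.
\end{equation}
The scheme $V=\Spec_{\sX_0}\mu_*\sO_{\sY_0}$ is reduced and finite over $\sX_0$. The fibers of $\mu$ are nonempty and geometrically connected, so $V\to\sX_0$ is a universal homeomorphism. It is an isomorphism at the generic points.

If $\sX_0$ is weakly normal, it follows that $V=\sX_0$. If $\sX_0$ is demi-normal, then $V\to\sX_0$ is an isomorphism in codimension one by Lemma \ref{lem:node} and \eqref{eq:seq}, and hence everywhere because $\sX_0$ is $S_2$. In both cases \eqref{eq:seq} shows that $t$ is injective on $R^1\mu_*\sO_\sY$. This coherent sheaf is supported on $\sX_0$, so it vanishes.

\smallskip
{\bf Step 2: $\mu$ is finite.}
Suppose not. Then the fiber over some closed point $x\in\sX_0$ contains a projective integral curve $C$. Since $\sY\to\Gamma$ is finite, $g|_C$ is not constant.

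Let $\sA^\vee$ be the dual abelian scheme. Let $\sL$ be the pullback of the Poincar\'e bundle to $\sY\times_O\sA^\vee$. On an affine neighborhood $U$ of the origin of $\sA^\vee_0$, the zero section is cut out by a regular sequence $s_1,\dots,s_r$ such that each $U_j=(s_{j+1}=\dots=s_r=0)$ is smooth over $O$. Write $\sL_j$ for the restriction of $\sL$ to $\sY\times_O U_j$, and $H^i_j$ for the stalk of $R^i(\mu\times\mathrm{id})_*\sL_j$ at $(x,0)$. For $j\geq1$ we have exact sequences
\[
H^0_j\to H^0_{j-1}\to H^1_j\xrightarrow{\ s_j\ }H^1_j\to H^1_{j-1}.
\]
Now $\sL_0\cong\sO_\sY$, so $H^1_0=0$ by Step 1. By induction and Nakayama's lemma, $H^1_j=0$ for all $j$. Therefore $H^0_r\to H^0_0$ is surjective.

Lift the section $1$ of $\sL_0$ to $H^0_r$. The lift has no zero on $\mu^{-1}(x)\times\{0\}$. Since $\mu$ is proper, it trivializes $\sL$ over a neighborhood of $(x,0)$. Thus $g^*L|_C$ is trivial for all $L$ in a nonempty open subset of $\Pic^0(\sA_0)$. If $C^\nu$ is the normalization of $C$, it follows that the homomorphism $\Pic^0(\sA_0)\to\Jac(C^\nu)$ is zero. So is its dual $\Jac(C^\nu)\to\sA_0$. Hence $g|_C$ is constant, a contradiction.
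\end{proof}

Note that $\sX$ was not assumed to be proper. Applying the theorem both to a proper model and to an open subset of it gives our obstruction.

\begin{theorem}\label{thm:obstruction}
Let $X$ be a proper, geometrically normal $K$-variety, and let $\Sigma\subseteq X$ be closed of codimension at least two. Suppose that we are given
\begin{enumerate}
\item a homomorphism $h:\sA\to\sA'$ of abelian schemes over $O$ with $dh_0=0$;
\item morphisms $f:X\to\sA'_K$ and $g:X\setminus\Sigma\to\sA_K$ with $h\circ g=f|_{X\setminus\Sigma}$;
\item a smooth $O$-scheme $W$, a morphism $\psi:W\to\sA'$ with $d\psi_0\neq0$, and a morphism $\sigma:W_K\to X$ with $f\circ\sigma=\psi_K$.
\end{enumerate}
Then over no extension of $O$ does $X$ have a proper model with weakly normal or demi-normal special fiber.
\end{theorem}

\begin{proof}
The hypotheses are preserved by extensions of $O$, so suppose that $\sX$ is such a model over $O$ itself. Let $\overline\Sigma$ be the closure of $\Sigma$ in $\sX$. The fiber $\sX_0$ has pure dimension $\dim X$, and $\dim\overline\Sigma_0\leq\dim\Sigma$. So $\overline\Sigma_0$ has codimension at least two in $\sX_0$. By Theorem \ref{thm:extend}, the given morphisms extend to
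\[
f:\sX\to\sA'\qquad\text{and}\qquad g:\sX\setminus\overline\Sigma\to\sA,
\]
and $h\circ g=f$ on $\sX\setminus\overline\Sigma$.

Let $a$ be a regular function on an open set $U\subseteq\sA'_0$. The function $h_0^*a$ has zero differential on a smooth variety over a perfect field, so it is a $p$-th power. Hence $f_0^*a$ is a $p$-th power on $f_0^{-1}(U)\setminus\overline\Sigma_0$. By Lemma \ref{lem:roots}, it is a $p$-th power on all of $f_0^{-1}(U)$.

Let $w$ be a generic point of $W_0$ at which $d\psi_0\neq0$. The ring $\sO_{W,w}$ is a discrete valuation ring and $\sX$ is proper, so $\sigma$ extends to $\Spec\sO_{W,w}\to\sX$. The equality $f\circ\sigma=\psi$ continues to hold. Consequently $\psi_0^*a=\sigma_0^*f_0^*a$ is a $p$-th power in $k(w)$ for every function $a$ regular near $\psi_0(w)$. This says that $d\psi_0=0$ at $w$, a contradiction.
\end{proof}

\section{Applications}

In Section \ref{sec:aux} we construct the varieties to which Theorem \ref{thm:obstruction} will be applied. The results stated in the introduction are deduced in Section \ref{sec:cons}.

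\begin{notation}\label{not:AE}
Fix $O$, $(A,\alpha)$ and $(E,\epsilon)$ as in Lemma \ref{lem:curves}. Unmarked products are over $O$. The group $G=\bZ/p$ acts on $A$ by translation by $\alpha$, and on $E$ by translation by $\epsilon$.

The action on $A$ is free, so $A\to A':=A/G$ is an \'etale $G$-torsor. Let $\varphi:E\to E'$ be the quotient by the closure of $\langle\epsilon_K\rangle$, which is a finite flat subgroup scheme of order $p$. Then $\varphi_K$ is an \'etale $G$-torsor. On the other hand $\ker\varphi_0$ is infinitesimal, so $d\varphi_0=0$, and $G$ acts trivially on $E_0$. Set
\[
\sA=(A\times E)/\langle(\alpha,\epsilon)\rangle,\qquad h:\sA\to E',\quad h[a,e]=\varphi(e).
\]
Then $\sA$ is an abelian scheme, $\sA_0=A'_0\times_k E_0$, and $h_0=\varphi_0\circ\mathrm{pr}_2$. In particular $dh_0=0$.
\end{notation}

\subsection{Auxiliary results}\label{sec:aux}

\subsubsection{A surface with simple elliptic singularities}
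Embed $A'$ in $\bP^2_O$ as a cubic $c(u_0,u_1,u_2)=0$, and let $M$ be the pullback of $\sO(1)$ to $A$. Set
\[
R'=O[u_0,u_1,u_2]/(c),\qquad R=\bigoplus_{m\geq0}H^0(A,M^m).
\]
The ring $R$ is finite over $R'=R^G$. It is flat over $O$, and its formation commutes with base change. Thus its geometric fibers are normal cones over elliptic curves. The map $\Spec R\to\Spec R'$ is a $G$-torsor away from the vertex section.

Let $d\in\{2,3\}$. By Bertini's theorem, a general form of degree $d$ in $k[u_0,u_1,u_2,x,y]$ cuts the cubic $(c=0)\subseteq\bP^4_k$ in a surface that is smooth away from the line $u_0=u_1=u_2=0$. It also has $d$ distinct zeros on that line, none with $x=0$. After scaling, lift it to a form $\Phi$ over $O$ with
\[
\Phi(0,0,0,x,y)=\prod_{i=1}^d(y-a_ix),
\]
where the $a_i\in O$ are distinct modulo $t$. Define
\[
Z'=\Proj R'[x,y]/(\Phi)\subseteq\bP^4_O,\qquad Z=\Proj R[x,y]/(\Phi).
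\]
The group $G$ acts on $Z$ over $Z'$. The points $[x:y]=[1:a_i]$ give $d$ disjoint $G$-fixed sections of $Z$, which we call the \emph{vertices}. Away from them there is a $G$-equivariant projection $\rho$ to $A$.

\begin{lemma}\label{lem:Z}
With the notation above:
\begin{enumerate}
\item $Z$ is smooth over $O$ away from the vertices, and \'etale over $\Spec R$ near them. The same holds for $Z'$ and $\Spec R'$. The geometric fibers of $Z$ and $Z'$ are integral normal surfaces.
\item $\omega_{Z/O}$ is the pullback of $\omega_{Z'/O}\cong\sO(d-2)$.
\item There is a $G$-equivariant projective birational morphism $r:\widetilde Z\to Z$ such that $\widetilde Z$ and the exceptional divisor $D$ are smooth over $O$, the action of $G$ on $\widetilde Z$ is free, and $K_{\widetilde Z}+D=r^*K_Z$.
\item The geometric fibers of $Z$ and $Z'$ are log canonical. Those of characteristic $p$ are $F$-pure.
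\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $Z'$ is a flat complete intersection of type $(3,d)$. In the chart $x=1$, the derivative $\partial\Phi/\partial y$ is a unit at the vertices. So $Z'\to\Spec R'$ and its base change $Z\to\Spec R$ are \'etale there. The non-smooth locus of $Z'$ is proper over $O$ and meets $Z'_0$ only at the vertices. It therefore consists of the vertex sections. Away from them $Z\to Z'$ is a $G$-torsor. The geometric fibers of $Z'$ are connected and normal, hence integral. Those of $Z$ are normal, and they are connected because each vertex has a single preimage. This proves (a).

In (b), both sheaves are reflexive and they agree away from the vertices.

For (c), the total space of $M^{-1}$ resolves $\Spec R$, and the zero section has discrepancy $-1$ because $\omega_{A/O}$ is trivial. Pull this resolution back to $Z$ near each vertex to obtain $\widetilde Z$. Then $\rho$ extends to an equivariant morphism $\widetilde Z\to A$, so the action is free.

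For (d), the same resolution shows that a cone over an elliptic curve is log canonical. The fibers of $A$ of characteristic $p$ have a point of order $p$. So they, and the isogenous fibers of $A'$, are ordinary and hence Frobenius split. Their section rings are therefore $F$-pure.
\end{proof}

\subsubsection{Twisted products}
Let $W$ be a smooth projective $O$-scheme with geometrically connected fibers, and let $\psi:W\to E'$ be a morphism. Then $B=(W\times_{E'}E)_K$ is an \'etale $G$-torsor over $W_K$. Using the diagonal action, set
\[
X(d,\psi)=(Z_K\times_K B)/G.
\]

\begin{lemma}\label{lem:X}
The scheme $X=X(d,\psi)$ is a projective, geometrically normal, Gorenstein, log canonical variety of dimension $\dim W_K+2$. It is geometrically $F$-pure if $K$ has characteristic $p$. There is a finite morphism $\nu:X\to(Z'\times W)_K$ with
\[
\omega_X\cong\nu^*\big(\sO(d-2)\boxtimes\omega_{W_K}\big).
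\]
\end{lemma}

\begin{proof}
The morphism $X\to W_K$ becomes the product $Z_K\times_K B$ after the \'etale base change $B\to W_K$. So the first two assertions follow from Lemma \ref{lem:Z}. Away from the vertices, $Z_K\times_K B\to(Z'\times W)_K$ is a $(G\times G)$-torsor. The induced finite morphism $\nu$ is therefore \'etale in codimension one, which gives the formula for $\omega_X$.
\end{proof}

The next lemma produces stable families. It allows an arbitrary action of $G$ on the second factor, because $G$ already acts freely on $\widetilde Z$.

\begin{lemma}\label{lem:stable}
Let $d=3$. Let $Q$ be smooth and projective over $O$, and let $\sB\to Q$ be a flat projective family of nodal curves. Suppose that $\sB_K$ is a smooth variety, that $\omega_{\sB/O}$ is ample, and that $G$ acts on $\sB$ over $O$. Then
\[
\sX=(Z\times\sB)/G
\]
is a stable family and $pK_\sX$ is Cartier. The fiber $\sX_0$ is reduced, and its codimension one points are regular points or nodes.
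\end{lemma}

\begin{proof}
The scheme $Z\times\sB$ has normal generic fiber and reduced special fiber. So it is normal, and so is $\sX$. The quotient map $q$ is \'etale away from the product of the vertices with $\sB$, a set of codimension two in each fiber. Hence, in codimension at most one, $\sX_0$ is \'etale locally isomorphic to $Z_0\times_k\sB_0$. Since $\sX_0$ is also $S_1$, the last assertion follows.

The line bundle $\omega_{Z\times\sB/O}$ is ample by Lemma \ref{lem:Z}(b). If $e$ generates it on a $G$-stable neighborhood of an orbit, then $\prod_{\gamma\in G}\gamma(e)$ is an invariant generator of its $p$-th power. As $q$ is \'etale in codimension one, $pK_\sX$ is Cartier and $q^*K_\sX=K_{Z\times\sB}$. In particular $K_\sX$ is ample.

Set $\sY=(\widetilde Z\times\sB)/G$ and $S=(D\times\sB)/G$, and let $\mu:\sY\to\sX$ be the induced proper birational morphism. By Lemma \ref{lem:Z}(c), the map $\widetilde Z\times\sB\to\sY$ is \'etale and
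\[
K_\sY+S+\sY_0=\mu^*(K_\sX+\sX_0),
\]
as one checks after pulling back to $\widetilde Z\times\sB$. Now apply Lemma \ref{lem:lc} to the nodal family $\widetilde Z\times\sB\to\widetilde Z\times Q$ and the divisor $D\times Q+(\widetilde Z\times Q)_0$. It shows that $(\sY,S+\sY_0)$ is log canonical. Hence so is $(\sX,\sX_0)$.
\end{proof}

\subsection{Consequences}\label{sec:cons}

\begin{theorem}\label{thm:nomodel}
If $d\psi_0\neq0$, then over no extension of $O$ does the variety $X(d,\psi)$ have a proper model with weakly normal or demi-normal special fiber.
\end{theorem}

\begin{proof}
Write $X=X(d,\psi)$, and denote its points by $[z,w,e]$, where $\psi(w)=\varphi(e)$. Each vertex of $Z$ is fixed by $G$, so it defines a section of $X\to W_K$. Let $\sigma$ be one of these sections and let $\Sigma$ be the union of their images. It has codimension two. Define
\[
f:X\to E'_K,\quad f[z,w,e]=\psi(w),\qquad
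g:X\setminus\Sigma\to\sA_K,\quad g[z,w,e]=[\rho(z),e].
\]
The morphism $g$ is well defined because $\rho$ is equivariant. We have $h\circ g=f$ on $X\setminus\Sigma$ and $f\circ\sigma=\psi_K$. Since $dh_0=0$ by Notation \ref{not:AE}, Theorem \ref{thm:obstruction} applies.
\end{proof}

We fix a curve for the next three corollaries. Choose a prime $\ell\neq p$, a line bundle $N$ of degree $2$ on $E'$, and a section of $N^\ell$ whose restriction to $E'_0$ has only simple zeros. Let $C\to E'$ be the associated cyclic cover of degree $\ell$. Then $C$ is a smooth projective curve over $O$ of genus at least two, and $C_0\to E'_0$ is separable.

\begin{corollary}\label{cor:main}
For every $n\geq3$ there is a projective, geometrically normal, Gorenstein, log canonical $n$-fold $X$ over $K$, with $\omega_X$ ample, which over no extension of $O$ has a proper model with demi-normal or weakly normal special fiber. If $K$ has characteristic $p$, then $X$ is geometrically $F$-pure. The same holds with $\omega_X\cong\sO_X$ in place of ampleness.
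\end{corollary}

\begin{proof}
For the ample case, take $d=3$ and $W=C^{n-2}$, and let $\psi$ be the first projection followed by $C\to E'$. For the trivial case, take $d=2$ and $W=(E')^{n-2}$, and let $\psi$ be the first projection. Apply Lemma \ref{lem:X} and Theorem \ref{thm:nomodel}.
\end{proof}

\begin{corollary}\label{cor:three}
After a finite extension of $O$, the canonically polarized $n$-fold constructed in Corollary \ref{cor:main} is the generic fiber of a stable family $\sX$ with $pK_\sX$ Cartier. The special fiber $\sX_0$ is reduced and at worst nodal in codimension one, but it is not $S_2$.
\end{corollary}

\begin{proof}
The smooth curve $B_1=(C\times_{E'}E)_K$ is geometrically connected because $\ell$ and $p$ are coprime, and its genus is at least two. After a finite extension it has a stable model $\sB_1$, and the action of $G$ extends to $\sB_1$ by uniqueness \cite{DM}. Apply Lemma \ref{lem:stable} with $Q=C^{n-3}$ and $\sB=\sB_1\times Q$. If $\sX_0$ were $S_2$ it would be demi-normal, contrary to Corollary \ref{cor:main}.
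\end{proof}

\begin{corollary}\label{cor:four}
For every $n\geq4$ there is a stable family $\sX$ of $n$-folds over $O$ with the following properties.
\begin{enumerate}
\item $K_\sX$ is Cartier, and $\sX_K$ has all the properties listed in Corollary \ref{cor:main} for the ample case.
\item $\sX_0$ is integral and regular in codimension one, but it is not $S_2$.
\item The normalization $\sX_0^\nu$ is $F$-pure and a local complete intersection, and
\[
h^0\big(\sX_0^\nu,\omega_{\sX_0^\nu}^{m}\big)>h^0\big(\sX_K,\omega_{\sX_K}^{m}\big)\qquad\text{for all }m\gg0.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Taking products with $C^{n-4}$, we may assume that $n=4$. A general pencil of plane quartics over $k$ has smooth total space and smooth general member. All of its members are nodal, since quartics with a worse singularity form a set of codimension at least two. Lift such a pencil to $\sC\subseteq\bP^2_O\times\bP^1_O$. Then $\sC\to\bP^1_O$ is a family of nodal curves, and $\omega_{\sC/\bP^1}\cong\sO(1,1)$ is ample.

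Choose a double cover $E'\to\bP^1_O$ whose special fiber is separable and is \'etale over the finitely many points where $\sC_0\to\bP^1_k$ has a singular fiber. This can be arranged by composing the Weierstrass double cover with an automorphism of $\bP^1_O$. Set
\[
W=E'\times_{\bP^1}\sC,\qquad \sB=W\times_{E'}E=E\times_{\bP^1}\sC.
\]
Then $W$ is smooth over $O$ with geometrically connected fibers, and the projection $\psi:W\to E'$ has $d\psi_0\neq0$. The morphism $\sB\to E$ is a family of nodal curves, and $\sB_K$ is a smooth variety. The sheaf $\omega_{\sB/O}$ is the pullback of $\sO(1,1)$, so it is ample. By Lemma \ref{lem:stable}, $\sX=(Z\times\sB)/G$ is a stable family. Its generic fiber is $X(3,\psi)$. By Theorem \ref{thm:nomodel}, its special fiber is not demi-normal, and hence not $S_2$.

A generator of $\omega_{E/O}$ is invariant under translations. Therefore $\omega_{Z\times\sB/O}$ is $G$-equivariantly isomorphic to the pullback of $\sO(1)\boxtimes\sO(1,1)$ from $Z'\times\sC$. The quotient map is \'etale in codimension one, so $\omega_{\sX/O}$ is the pullback of the same line bundle. This proves (a).

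The surface $\sB_0$ is a generically smooth family of nodal curves over $E_0$. Its singular points are \'etale locally of the form $uv=s^j$, so it is normal, $F$-pure and a local complete intersection. The group $G$ acts trivially on it. We obtain a finite morphism
\[
Z'_0\times_k\sB_0=(Z_0\times_k\sB_0)/G\longrightarrow\sX_0.
\]
It is an isomorphism where the action is free, that is, outside a set of codimension two. So it is the normalization, and (b) follows. Its source is $F$-pure and a local complete intersection by Lemma \ref{lem:Z}, and its canonical bundle is the pullback of $\omega_{\sX/O}$. Finally, $\sO_{\sX_0^\nu}/\sO_{\sX_0}$ is a nonzero coherent sheaf. Serre vanishing and flatness now give the inequality in (c).
\end{proof}

\begin{remark}
Suppose that $O$ is a local ring of a smooth curve over $k$. In Corollary \ref{cor:four}, the generic fiber and the normalization of the special fiber are both $F$-pure, the different is zero, and $K_\sX$ has index one. Nevertheless $(\sX,\sX_0)$ is not sharply $F$-pure. Otherwise no $F$-pure center of $\sX$ would lie in $\sX_0$, and \cite[Theorem 3.8]{PS} would make $\sX_0$ an $S_2$ scheme.
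\end{remark}

\begin{question}\label{q:klt}
Let $\sX$ be a stable family of $n$-folds with smooth generic fiber. Is $\sX_0$ an $S_2$ scheme when $p$ is large in terms of $n$? In this case $\sX$ is klt. So in equal characteristic a negative answer would also answer Totaro's question of whether klt singularities of fixed dimension are Cohen--Macaulay in large characteristic \cite[Section 6]{Totaro}. Theorem \ref{thm:obstruction} does not help here, because on a smooth variety the morphism $g$ extends across $\Sigma$.
\end{question}

\end{document}
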